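# Soliton Slides, Lattice Translation and the Kolmogorov Property of the Infinite Toda Lattice at Thermal Equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ergodic problem for the Toda lattice on $\mathbb Z$ at thermal equilibrium. We prove that, at every temperature and pressure, each nontrivial space-time translation is a Kolmogorov automorphism. In particular the time evolution is ergodic and mixing, and its spectrum is absolutely continuous apart from the constants. Correlations of square integrable observables decay in time uniformly over space. The proof adapts the slides of periodic soliton cellular automata. We change the angle variable of a single soliton by an explicit, measure preserving formula. The change is invisible at large times because the soliton escapes. Yet for a large soliton it nearly translates the part of the lattice that has been crossed. Ergodicity in time is thereby reduced to ergodicity in space.

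*Mathematics Subject Classification:* 37A60; 37K60; 37A25; 82C23

## 1 Introduction

### 1.1 Background

In [KT], Kuniba and Takagi developed an inverse scattering scheme, conjectural in higher rank, for a periodic soliton cellular automaton. It extends the rank one theory of [KTT]. Every soliton has its own phase, the commuting time evolutions $T_l$ translate the phases, and the phases are identified under operations called *slides* [KT, Section 3.1]. In rank one, this identification says that advancing the phase of one soliton of amplitude $l$ by a full period has the same effect as $T_l^{-2}$. Since $T_1$ is the cyclic shift, *a translation of the lattice can be produced by moving a single soliton*.

We apply this idea to the Toda lattice
$$\dot a_n=\tfrac12a_n(b_n-b_{n+1}),\qquad \dot b_n=a_{n-1}^2-a_n^2\qquad(n\in\mathbb Z).\tag{1.1}$$
In terms of positions and momenta, $a_n=e^{(q_n-q_{n+1})/2}$ and $b_n=p_n$. Fix $\beta,\theta>0$. The *thermal equilibrium* $\mu$ makes all these variables independent, with densities proportional to
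$$a^{2\theta-1}e^{-\beta a^2}\quad(a>0),\qquad e^{-\beta b^2/2}\quad(b\in\mathbb R).$$

Whether an infinite Hamiltonian system is ergodic with respect to its Gibbs measure is a classical problem of statistical mechanics. It was solved in the 1970s for the ideal gas [VS], hard rods [Si, AGL] and harmonic lattices [LL], each of which reduces to free motion. The dynamics of anharmonic lattices was constructed in the same period [LLL]. As far as we know, ergodicity has remained open for the Toda lattice, as for other deterministic, translation invariant chains with a smooth anharmonic interaction.

The following table shows how the objects of [KT] are replaced here.

| periodic automaton | infinite Toda lattice |
|---|---|
| amplitude of a soliton | eigenvalue $\lambda$ of the Lax operator |
| phase of a soliton | norming constant of its eigenvector |
| advancing one phase | the flow $\Psi_s$ in (3.1) |
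| translation from a soliton of amplitude 1 | translation from a soliton with $\lambda\to\pm\infty$ |

### 1.2 A quick exposition

Let $\Phi_t$ be the flow of (1.1) and $\sigma$ the lattice shift. We prove the following for all $\beta,\theta>0$.

- For every $(j,\tau)\in\mathbb Z\times\mathbb R$ other than $(0,0)$, the map $\sigma^j\Phi_\tau$ is a Kolmogorov automorphism (Theorem 4.4).
- For $f,g\in L^2(\mu)$, the covariance of $f\circ\sigma^n\Phi_t$ and $g$ tends to zero as $|n|+|t|\to\infty$ (Theorem 4.5).
- Time averages equal Gibbs averages, and every initial law absolutely continuous with respect to $\mu$ returns to equilibrium (Corollary 4.6).

The mechanism can already be seen on four sites.

**Example 1.1.** The Jacobi matrix with diagonal $b$ and off-diagonal $a$ given below has an eigenvalue $\lambda\approx1000.009$. Its eigenvector is concentrated on the last site. Applying (3.1) and letting $s\to\infty$ moves the eigenvector to the first site. To three decimals,
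$$\begin{aligned}b&=(1,\,2,\,3,\,1000)&&\longmapsto\quad(1000.009,\ 0.998,\ 1.994,\ 2.999),\\ a&=(1,\,2,\,3)&&\longmapsto\quad(0,\ 0.999,\ 1.998).\end{aligned}$$
The entries that the soliton has crossed are shifted by one site, up to a small error.

A typical infinite configuration contains arbitrarily large solitons, and some of them travel to infinity. An event determined by observations near the origin at remote times does not notice a slide of such a soliton. We show that it therefore does not notice a translation either, and so has probability zero or one.

### 1.3 Related works

1. The interpretation of localized Lax eigenvectors as solitons is due to Bulchandani, Cao and Moore [BCM] and Aggarwal [A1]. Aggarwal [A2] determined their effective velocities for small $\theta$. Aggarwal and Nicoletti studied fluctuations [AN1] and proved a hydrodynamic limit [AN2], as predicted by generalized hydrodynamics [Sp]. Ergodicity is a different question, since it concerns every measurable function of the configuration. We do not use these results. The much weaker Proposition 4.1 is all we need about velocities.

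2. Formula (3.1) is a known isospectral deformation, belonging to the double commutation method of Gesztesy and Teschl [GT, T]. Lemma 2.4 uses the fractional moments of Aizenman and Molchanov [AM]. Theorem 2.5 is a form of spectral averaging [KS, SW]. Palm measures were used to study soliton speeds in the box-ball system in [FNRW]. We give proofs of the versions needed here.

3. The use of asymptotic pairs of orbits goes back to Hopf, and its combination with the Banach–Saks theorem follows Coudène [C]. Our main new step is Theorem 4.2, which shows that the asymptotic pairs produced by slides leave no nonconstant function invariant. From [KT] we take only the idea described above, and we assume none of its conjectures.

### 1.4 Contents of paper

Section 2 constructs the dynamics and the law of a typical soliton. Section 3 introduces the slides and shows that they preserve this law and approximate the lattice shift. Section 4 derives the ergodic properties. Appendices A and B contain the arguments that pass through finite volume.

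## 2 Infinite Toda lattice and its solitons

### 2.1 Definition of dynamics

Let $\Omega=((0,\infty)\times\mathbb R)^{\mathbb Z}$. We write its elements as $x=(x_n)$ with $x_n=(a_n,b_n)$, and set $(\sigma x)_n=x_{n+1}$. On one site we use the distance
$$d\big((a,b),(a',b')\big)=|\log a-\log a'|+|b-b'|.$$
A function is *local* if it depends on finitely many sites. Expectation under $\mu$ is denoted by $\mathbb E$.

A solution of (1.1), defined for all $t\in\mathbb R$, is *tame* if for each $T$
$$\sup_{|t|\le T}\big(a_n(t)+|b_n(t)|\big)=O\big((1+|n|)^{1/2}\big).$$

**Lemma 2.1.** *Let $y_n$ $(n\in\mathbb Z)$ be continuous vector valued functions on $[-T,T]$ such that $|y_n(t)|\le C(1+|n|)^C$ and*
$$|y_n(t)|\le C(1+|n|)^{1/2}\Big|\int_0^t\max_{|m-n|\le1}|y_m(t')|\,dt'\Big|.$$
*Then all the $y_n$ vanish.*

*Proof.* Iterating $k$ times gives $|y_n(t)|\le C(CT)^k(1+|n|+k)^{C+k/2}/k!$, which tends to zero. ∎

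Let $\Omega_*$ be the set of initial values of tame solutions. The next statement is standard, cf. [LLL, A1]. We prove it because we need this particular uniqueness class.

**Proposition 2.2.** *A tame solution is determined by its initial value. The set $\Omega_*$ is Borel and has measure one. The resulting flow $\Phi_t$ on $\Omega_*$ is Borel, commutes with $\sigma$ and preserves $\mu$.*

*Proof.* The equations are quadratic, so Lemma 2.1 applies to the difference of two tame solutions with the same initial value. This gives uniqueness, the flow property and commutation with $\sigma$. Tame solutions form a Borel subset of $C(\mathbb R,\Omega)$ on which evaluation at $t=0$ is injective. The measurability claims follow from the Lusin–Souslin theorem.

For $N$-periodic data, (1.1) is divergence free in the variables $(\log a_n,b_n)$. It conserves the sums of $b_n^2/2+a_n^2$ and of $\log a_n$ over a period. Hence it has global solutions and preserves the $N$-site product measure.

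For these stationary solutions, $\log a_n$, $a_n$, $b_n$ and their time derivatives have fourth moments bounded uniformly in $N,n,t$. Their laws are therefore tight in $C(\mathbb R,\Omega)$. A limit point is a stationary random solution whose law at each time is $\mu$. It satisfies $\mathbb E\sup_{|t|\le T}(a_n+|b_n|)^4\le C_T$, so it is almost surely tame by the Borel–Cantelli lemma. ∎

### 2.2 Lax operator

The Lax pair [F] is
$$(L\psi)_n=a_{n-1}\psi_{n-1}+b_n\psi_n+a_n\psi_{n+1},\qquad(B\psi)_n=\tfrac12(a_{n-1}\psi_{n-1}-a_n\psi_{n+1}),$$
and (1.1) reads $\dot L=[B,L]$.

For $x\in\Omega_*$, the series $\sum1/a_n$ diverges at both ends. By Carleman's criterion [T], $L$ is then essentially self-adjoint on finitely supported vectors. Moreover, a solution of $L\psi=\lambda\psi$ that is square summable at a given end is unique up to a scalar. Indeed, the constant Wronskian of two such solutions, divided by $a_n$, is summable at that end and so must vanish. In particular, eigenvalues are simple.

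For a real unit vector $\psi\in\ell^2(\mathbb Z)$, put
$$u_n=\sum_{m\le n}\psi_m^2,\qquad J_n=a_n\psi_n\psi_{n+1}.$$
An eigenvector of $L$ cannot vanish at two consecutive sites, so it has $0<u_n<1$ for all $n$.

**Lemma 2.3.** *The eigenvalues of $L$ are constant along a tame solution. The unit eigenvectors can be chosen to satisfy $\dot\psi=B\psi$ at each site, and then*
$$\dot u_n=-J_n,\qquad\dot J_n=a_n^2(\psi_n^2-\psi_{n+1}^2).\tag{2.1}$$

*Proof.* Let $\psi(0)$ be a unit eigenvector with eigenvalue $\lambda$. Truncate the antisymmetric matrix $B$ to finite intervals and apply the Arzelà–Ascoli theorem. This gives a solution of $\dot\psi=B\psi$ with $\|\psi(t)\|\le\|\psi(0)\|$. Bounded solutions are unique by Lemma 2.1. Repeating the construction from time $t$ therefore shows that the norm is constant.

The sequence $\eta=(L-\lambda)\psi$ is polynomially bounded and satisfies $\dot\eta=B\eta$, $\eta(0)=0$. By Lemma 2.1 it vanishes.

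We have $\frac d{dt}\psi_n^2=J_{n-1}-J_n$. Also $\sum_m(1+|m|)^{-1/2}\int_{-T}^T|J_m|\,dt<\infty$, so $\int_{-T}^T|J_m|\,dt\to0$ along a sequence $m\to-\infty$. Summing over the sites in $(m,n]$ gives the first equation in (2.1). For the second, differentiate $J_n$ and eliminate $\psi_{n-1}$ and $\psi_{n+2}$ by the eigenvalue equation. ∎

Given $\lambda$ and $N\ge1$, define $\chi^N=\chi^N(x,\lambda)$ by
$$\chi^N_0=1,\qquad(L\chi^N)_n=\lambda\chi^N_n\quad(0<|n|\le N),\qquad\chi^N_n=0\quad(|n|>N),$$
whenever these equations have a unique solution. It does not depend on $b_0$.

**Lemma 2.4.** *There are constants $\Lambda\ge16$ and $C$ such that the following holds for each $|\lambda|>\Lambda$. Almost surely, all the $\chi^N$ exist and converge at each site to a limit $\chi=\chi^\infty$. Moreover $\|\chi^N-\chi\|\to0$ in probability, and*
$$\mathbb E|\chi^N_n|^{1/2}\le C\,2^{-|n|}\qquad(1\le N\le\infty).\tag{2.2}$$

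The proof is given in Appendix A.

### 2.3 Law of a typical soliton

A *soliton* is a pair $\omega=(x,\lambda)$, where $x\in\Omega_*$ and $\lambda$ is an eigenvalue of $L$ with $|\lambda|>\Lambda$. We also regard it as a triple $(x,\lambda,\psi)$, with $\psi$ the real unit eigenvector up to sign. The products $\psi_m\psi_n=\langle\delta_m,1_{\{\lambda\}}(L)\delta_n\rangle$ are Borel functions of $(x,\lambda)$. Define a measure $\nu$ on solitons by
$$\int H\,d\nu=\mathbb E\sum_\lambda H(x,\lambda,\psi).$$
By Lemma 2.3, $\sigma$ and $\Phi_t$ act on solitons, keeping $\lambda$ fixed, and they preserve $\nu$.

Define $\nu^N$ in the same way from the restriction $L_N$ of $L$ to $[-N,N]$, with eigenvectors extended by zero. Put $\nu^\infty=\nu$. A *test function* is a bounded continuous function of $(x,\lambda,\psi)$ that is local in $x$, even in the unit vector $\psi\in\ell^2$, and zero for $\lambda$ outside a compact subset of $\{|\lambda|>\Lambda\}$.

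**Theorem 2.5.** *Let $\varrho$ be the density of $b_0$. Put $b^*=\lambda-a_{-1}\chi^N_{-1}-a_0\chi^N_1$, and let $x^*$ be $x$ with $b_0$ replaced by $b^*$.*

*(i) For $1\le N\le\infty$ and Borel $H\ge0$,*
$$\int\psi_0^2H\,d\nu^N=\int_{|\lambda|>\Lambda}\mathbb E\Big[\varrho(b^*)\,H\Big(x^*,\lambda,\frac{\chi^N}{\|\chi^N\|}\Big)\Big]\,d\lambda.\tag{2.3}$$

*(ii) For every test function $H$, we have $\int\psi_0^2H\,d\nu^N\to\int\psi_0^2H\,d\nu$.*

*(iii) Almost surely, the spectrum of $L$ in $\{|\lambda|>\Lambda\}$ is pure point.*

This is also proved in Appendix A.

Set $P=\psi_0^2\,\nu$, a measure of total mass at most one. Since $\sum_n\psi_n^2=1$ and $\nu$ is shift invariant, every Borel $h\ge0$ satisfies
$$\int h\,d\nu=\int\sum_nh\circ\sigma^n\,dP.\tag{2.4}$$
Let $\mathcal I$ be the collection of shift invariant Borel sets of solitons. A set in $\mathcal I$ is $P$-null if and only if it is $\nu$-null.

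**Remark 2.6.** If a map $S$ preserves $\nu$ and commutes with $\sigma$, then it preserves the finite measure $P|_{\mathcal I}$. To see this, take $h=(\psi_0^2\,1_A)\circ S$ in (2.4), with $A\in\mathcal I$.

## 3 Slides

### 3.1 Action-angle variables of a soliton

For $s\in\mathbb R$, put $\kappa=e^s-1$ and $g_n=1+\kappa u_n$. The numbers $g_n$ lie between $1$ and $e^s$. Define the *slide* $\Psi_s(x,\lambda,\psi)=(x',\lambda,\psi')$ by
$$a'_n=a_n\frac{\sqrt{g_{n-1}g_{n+1}}}{g_n},\qquad b'_n=b_n+\frac{\kappa J_n}{g_n}-\frac{\kappa J_{n-1}}{g_{n-1}},\qquad\psi'_n=\frac{e^{s/2}\psi_n}{\sqrt{g_{n-1}g_n}}.\tag{3.1}$$
Since $\psi_n'^2=e^s(u_n/g_n-u_{n-1}/g_{n-1})$, the vector $\psi'$ has norm one, and
$$u'_n=\frac{e^su_n}{g_n},\qquad1-u'_n=\frac{1-u_n}{g_n},\qquad J'_n=\frac{e^sJ_n}{g_n^2}.\tag{3.2}$$
Thus $\Psi_s$ fixes the action variable $\lambda$ and adds $s$ to the angle variable $\log\big(u_0/(1-u_0)\big)$.

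The change in $x$ is small away from the soliton. Indeed, (3.1) gives
$$d(x'_n,x_n)\le C_s\,e_n,\qquad e_n:=\psi_n^2+\psi_{n+1}^2+|J_{n-1}|+|J_n|.\tag{3.3}$$

**Proposition 3.1.** *The maps $\Psi_s$ send solitons to solitons and form a one-parameter group. They commute with $\sigma$ and with $\Phi_t$.*

*Proof.* Using $g_n-g_{n-1}=\kappa\psi_n^2$, we find
$$e^{-s/2}\sqrt{g_{n-1}g_n}\,(L'\psi')_n=a_{n-1}\psi_{n-1}\frac{g_n}{g_{n-1}}+b'_n\psi_n+a_n\psi_{n+1}\frac{g_{n-1}}{g_n}=(L\psi)_n.$$
Hence $L'\psi'=\lambda\psi'$.

Apply a second slide with parameter $s_2$, and put $\kappa_2=e^{s_2}-1$, $\bar\kappa=e^{s+s_2}-1$. By (3.2),
$$g_n(1+\kappa_2u'_n)=1+\bar\kappa u_n,\qquad\frac{\kappa J_n}{g_n}+\frac{\kappa_2J'_n}{1+\kappa_2u'_n}=\frac{\bar\kappa J_n}{1+\bar\kappa u_n}.$$
These identities give the group law. Commutation with $\sigma$ is clear.

Now apply (3.1) at each time along a tame solution. From (2.1),
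$$\frac d{dt}\log g_n=-\frac{\kappa J_n}{g_n},\qquad\frac{d^2}{dt^2}\log g_n=\frac{\kappa a_n^2(\psi_{n+1}^2-\psi_n^2)}{g_n}-\frac{\kappa^2J_n^2}{g_n^2}=a_n'^2-a_n^2.$$
The first identity yields $\dot a'_n=\frac12a'_n(b'_n-b'_{n+1})$. The second yields $\dot b'_n=a_{n-1}'^2-a_n'^2$. The solution $x'(t)$ is tame because $g_n$ is bounded above and below and $|J_n|\le a_n$. Hence $x'(0)\in\Omega_*$, and $x'(t)=\Phi_tx'(0)$ by uniqueness. ∎

**Theorem 3.2.** *Every slide $\Psi_s$ preserves $\nu$, and hence $P|_{\mathcal I}$.*

The proof is given in Appendix B.

### 3.2 Lattice translation from a large soliton

The *centre* of a soliton is $c=\min\{n:u_n\ge1/2\}$. By (3.2), the centre of $\Psi_s\omega$ is
$$c_s=\min\{n:(e^s+1)u_n\ge1\}.\tag{3.4}$$
It tends to $-\infty$ as $s\to\infty$. Call a site $n$ *regular* for $\omega$ if
$$u_{n-1}\le|\lambda|^{-3/2}\psi_n^2\qquad\text{and}\qquad a_{n-1}+|b_n|\le|\lambda|^{1/4}.$$

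**Lemma 3.3.** *Let $s\ge1$. Suppose that $n-1$, $n$ and $n+1$ are regular and greater than $c_s$. Then $d(x'_n,x_{n-1})\le C_1|\lambda|^{-1/2}$, where $C_1$ is an absolute constant.*

*Proof.* Let $m$ be one of the three sites. By (3.4), $g_{m-1}\le2e^su_{m-1}\le4\kappa u_{m-1}$. Therefore
$$g_m=\kappa\psi_m^2+g_{m-1}=\kappa\psi_m^2\big(1+O(|\lambda|^{-3/2})\big).$$
Regularity gives $|\psi_{m-1}/\psi_m|\le|\lambda|^{-3/4}$. The eigenvalue equation then gives
$$z_m:=a_m\psi_{m+1}/\psi_m=\lambda-b_m+O(|\lambda|^{-1/2}).$$
Hence $\kappa J_m/g_m=z_m\,\kappa\psi_m^2/g_m=\lambda-b_m+O(|\lambda|^{-1/2})$. Substituting into (3.1), we obtain
$$b'_n=b_{n-1}+O(|\lambda|^{-1/2}),\qquad a'_n=a_{n-1}\Big|\frac{z_n}{z_{n-1}}\Big|\big(1+O(|\lambda|^{-3/2})\big).$$
Finally $\log|z_n/z_{n-1}|=O(|\lambda|^{-3/4})$. ∎

**Lemma 3.4.** *There is a function $\gamma(\lambda)$, tending to zero as $|\lambda|\to\infty$, with the following property. For $\nu$-almost every soliton, the proportion of irregular sites in $(c-m,c]$ tends to $\gamma(\lambda)$ as $m\to\infty$.*

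*Proof.* Fix $\lambda$ and put $U_\lambda(x)=\sum_{k<0}\chi_k^2$. Define
$$\gamma(\lambda)=\mu\big(U_\lambda>|\lambda|^{-3/2}\ \text{ or }\ a_{-1}+|b_0|>|\lambda|^{1/4}\big).$$
By uniqueness of the solution square summable at $-\infty$, almost surely $\chi_n\ne0$ and
$$\chi_n^{-2}\sum_{k<n}\chi_k^2=U_\lambda(\sigma^nx)\qquad(n\le0).$$
By Birkhoff's theorem for $\sigma^{-1}$, the irregular sites of $(x^*,\lambda,\chi/\|\chi\|)$ have density $\gamma(\lambda)$ at $-\infty$. By (2.3) the assertion holds $P$-almost everywhere. It is shift invariant, so it holds $\nu$-almost everywhere.

By (2.2), $\mathbb E\,U_\lambda^{1/4}$ is bounded uniformly in $\lambda$. Moreover
$$U_\lambda=\chi_{-1}^2\,(1+U_\lambda\circ\sigma^{-1}),\qquad\chi_{-1}=\frac{a_{-1}}{\lambda-b_{-1}-a_{-2}\,(\chi_{-1}\circ\sigma^{-1})}.$$
The last denominator differs from $\lambda$ by a quantity that is bounded in probability. Thus $\lambda^2U_\lambda$ is bounded in probability as $|\lambda|\to\infty$, and $\gamma(\lambda)\to0$. ∎

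## 4 Ergodic properties from slides

### 4.1 Time average of the velocity

Define the position, velocity and width of a soliton by
$$X=\sum_nn\psi_n^2,\qquad v=\sum_nJ_n,\qquad W=\sum_{m,n}|m-n|^5\,\psi_m^2\,e_n.$$
The functions $v$ and $W$ are shift invariant. By (2.4) and Bessel's inequality,
$$\int\sum_n|J_n|\,dP=\int|J_0|\,d\nu\le\mathbb E\,a_0<\infty.$$

On the right side of (2.3) we have $|\psi_n|\le\min(1,|\chi_n|)$. Hence $\psi_n^2\le|\chi_n|^{1/2}$ and $|J_n|\le a_n|\chi_n|^{1/4}$. Since $\varrho$ is bounded, (2.2), (2.4) and the Cauchy–Schwarz inequality give
$$\int_{|\lambda|\le R}W\,dP=\int_{|\lambda|\le R}\psi_0^2\sum_n|n|^5e_n\,d\nu<\infty\qquad(R<\infty).\tag{4.1}$$
In particular the series for $X$ converges absolutely almost everywhere. Jensen's inequality gives
$$|n-X|^5\,e_n\le W.\tag{4.2}$$

We can write $X=\sum_n(1_{n\ge0}-u_n)$. By (2.1), for each $t$ and almost every $\omega$,
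$$X(\Phi_t\omega)-X(\omega)=\int_0^tv(\Phi_{t'}\omega)\,dt'.\tag{4.3}$$
By Remark 2.6, Birkhoff's theorem applies to $v$. The *asymptotic velocity*
$$\bar v(\omega)=\lim_{t\to\pm\infty}\frac1t\int_0^tv(\Phi_{t'}\omega)\,dt'$$
therefore exists and is finite for $\nu$-almost every $\omega$. It is shift invariant.

**Proposition 4.1.** *For every $w\in\mathbb R$ and $R\ge\Lambda$, we have $P(|\lambda|>R,\ \bar v\ne w)>0$.*

*Proof.* Define a finite signed measure on $\mathbb R$ by
$$\zeta(A)=\mathbb E\big[a_0\langle\delta_0,1_A(L)\delta_1\rangle-w\langle\delta_0,1_A(L)\delta_0\rangle\big].$$
Let $A\subset\{|\lambda|>R\}$. By Theorem 2.5(iii), formula (2.4) and conservation of $\lambda$,
$$\zeta(A)=\int_{\lambda\in A}(v-w)\,dP=\int_{\lambda\in A}(\bar v-w)\,dP.$$
If the proposition failed, $\zeta$ would be supported in $[-R,R]$. Its $k$th moment would then be $O(R^k)$.

All the variables have finite moments, so the $k$th moment of $\zeta$ equals $\mathbb E[a_0(L^k)_{01}]-w\,\mathbb E(L^k)_{00}$. Take $k$ odd and expand the matrix entries as sums over lattice paths. Each term of $(L^k)_{00}$ contains an odd power of some $b_n$, so its mean is zero. Each term of $a_0(L^k)_{01}$ has nonnegative mean, and one of these terms is $a_0^{k+1}$. The moment is thus at least $\mathbb E\,a_0^{k+1}$. Since $a_0$ is unbounded, this is not $O(R^k)$. ∎

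### 4.2 Functions invariant under slides

From now on, $x^s$ denotes the configuration of $\Psi_s\omega$, where $\omega=(x,\lambda)$.

**Theorem 4.2.** *Let $w\in[-\infty,\infty]$, and let $F$ be a bounded Borel function on $\Omega_*$. Suppose that for every positive integer $s$,*
$$F(x^s)=F(x)\qquad\text{for $\nu$-almost every $\omega$ with }\bar v(\omega)\ne w.$$
*Then $F$ is constant $\mu$-almost everywhere.*

*Proof.* The hypothesis for $w=\pm\infty$ implies that for $w=0$, so we may assume $w\in\mathbb R$.

Fix $\varepsilon>0$. Choose a bounded function $f$ and constants $K,M$ such that
$$\mathbb E|F-f|<\varepsilon,\qquad|f(x)-f(y)|\le K\max_{|n|\le M}d(x_n,y_n).$$
Put $h=|F-f|$. By Lemma 3.4 we can choose $R\ge\Lambda$ so that
$$KC_1|\lambda|^{-1/2}+2\|f\|_\infty(2M+3)\gamma(\lambda)<\varepsilon\qquad(|\lambda|>R).\tag{4.4}$$

Consider the sets
$$D_k=\Big\{\omega:\ \frac1m\sum_{n=c+1}^{c+m}h(\sigma^nx)\le\varepsilon\ \text{ for all }m\ge k\Big\}.$$
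They belong to $\mathcal I$. Their union has full measure by Birkhoff's theorem, since the solitons over a $\mu$-null set form a $\nu$-null set.

By Proposition 4.1 there is a soliton $\omega$ with $|\lambda|>R$ and $\bar v\ne w$ that has the following four properties. Each holds almost everywhere on that set.

(a) $F(\sigma^nx^s)=F(\sigma^nx)$ for all $n\in\mathbb Z$ and all integers $s\ge1$. This is the hypothesis applied to $\sigma^n\omega$.

(b) The averages of $h(\sigma^nx)$ and of $|f(\sigma^nx)-f(\sigma^{n-1}x)|$ over $n\in(c-m,c]$ converge to their $\mu$-means as $m\to\infty$.

(c) The conclusion of Lemma 3.4 holds.

(d) For some $k$, we have $\Psi_s\omega\in D_k$ for infinitely many integers $s\ge1$. This is Poincaré recurrence for $\Psi_1$, which preserves the finite measure $P|_{\mathcal I}$ by Theorem 3.2.

By (a),
$$|f(\sigma^nx)-f(\sigma^{n-1}x)|\le h(\sigma^nx)+h(\sigma^nx^s)+|f(\sigma^nx^s)-f(\sigma^{n-1}x)|.\tag{4.5}$$
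Average this over $n\in(c_s,c]$, the interval crossed by the soliton. Let $s\to\infty$ through the integers in (d), so that the length of the interval tends to infinity.

By (b), the left side converges to $\mathbb E|f-f\circ\sigma^{-1}|$, and the first term on the right converges to $\mathbb Eh<\varepsilon$. The average of the second term is eventually at most $\varepsilon$ by (d), because $c_s$ is the centre of $\Psi_s\omega$.

By Lemma 3.3, the third term is at most $KC_1|\lambda|^{-1/2}$ whenever all sites within distance $M+1$ of $n$ are regular and lie in $(c_s,c]$. By (c), the remaining $n$ have upper density at most $(2M+3)\gamma(\lambda)$. By (4.4), the upper limit of the average of the third term is less than $\varepsilon$.

We conclude that $\mathbb E|f-f\circ\sigma^{-1}|\le3\varepsilon$, and so $\mathbb E|F-F\circ\sigma^{-1}|\le5\varepsilon$. Since $\varepsilon$ is arbitrary, $F$ is shift invariant. It is constant because $\mu$ is ergodic under $\sigma$. ∎

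### 4.3 Kolmogorov property

We first show that a slide cannot be seen by an observer whose velocity differs from that of the soliton.

**Lemma 4.3.** *Let $(n_k,t_k)\in\mathbb Z\times\mathbb R$ satisfy $\sum_k|t_k|^{-2}<\infty$ and $n_k/t_k\to w\in[-\infty,\infty]$. For $\nu$-almost every $\omega$ with $\bar v\ne w$, and for every $s\in\mathbb R$ and $i\in\mathbb Z$,*
$$d\big((\Phi_{t_k}x^s)_{n_k+i},\,(\Phi_{t_k}x)_{n_k+i}\big)=O(|t_k|^{-3}).$$

*Proof.* By (4.1), Remark 2.6, Markov's inequality and the Borel–Cantelli lemma, almost every $\omega$ has $W(\Phi_{t_k}\omega)\le t_k^2$ for large $k$. By (4.3), $X(\Phi_{t_k}\omega)/t_k\to\bar v$. If $\bar v\ne w$, there is therefore $\delta>0$ such that $|n_k+i-X(\Phi_{t_k}\omega)|\ge\delta|t_k|$ for large $k$. Then (4.2) gives $e_{n_k+i}(\Phi_{t_k}\omega)=O(|t_k|^{-3})$. Since $\Phi_{t_k}\Psi_s=\Psi_s\Phi_{t_k}$, the claim follows from (3.3). ∎

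Recall that an automorphism of a Lebesgue probability space is a *Kolmogorov automorphism* if and only if it has no nontrivial factor of zero entropy. We use three classical facts [R].

- **(K1)** A finite valued stationary process with trivial tail generates a Kolmogorov factor.
- **(K2)** A Kolmogorov factor is independent of every factor of zero entropy.
- **(K3)** A Kolmogorov automorphism is mixing of all orders and has countable Lebesgue spectrum on the orthogonal complement of the constants.

A *grid partition* of $\Omega$ is a finite partition obtained by cutting finitely many of the coordinates $\log a_n$, $b_n$ at finitely many values. We write $\xi(x)$ for the cell of $\xi$ containing $x$.

**Theorem 4.4.** *Let $\beta,\theta>0$ and $T=\sigma^j\Phi_\tau$ with $(j,\tau)\ne(0,0)$. For every grid partition $\xi$, the process $(\xi(T^kx))_{k\in\mathbb Z}$ has trivial two-sided tail. Consequently $T$ is a Kolmogorov automorphism of $(\Omega_*,\mu)$.*

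*Proof.* For $\tau=0$ the first claim is Kolmogorov's zero-one law. Let $\tau\ne0$ and put $w=j/\tau$.

The variables $\log a_n$ and $b_n$ have bounded densities. So the probability that a coordinate of $T^kx$ lies within $k^{-2}$ of one of its cuts is $O(k^{-2})$. Almost surely this happens for only finitely many $k$.

Apply Lemma 4.3 to the sequences $(kj,k\tau)$ and $(-kj,-k\tau)$. For almost every soliton with $\bar v\ne w$, the relevant coordinates of $T^kx^s$ and $T^kx$ differ by $O(|k|^{-3})$. Hence
$$\xi(T^kx^s)=\xi(T^kx)\qquad\text{for all but finitely many }k\in\mathbb Z.$$
Up to a null set, an event in the two-sided tail is the preimage of a Borel set of sequences that is invariant under finite changes. The indicator of this preimage satisfies the hypothesis of Theorem 4.2. The event therefore has probability zero or one.

By (K1) and (K2), a zero entropy factor of $T$ is independent of every grid partition. An increasing sequence of grid partitions generates the Borel sets, so such a factor is trivial. ∎

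### 4.4 Mixing in space-time and return to equilibrium

**Theorem 4.5.** *For all $\beta,\theta>0$ and $f,g\in L^2(\mu)$,*
$$\lim_{|n|+|t|\to\infty}\mathbb E\big[(f\circ\sigma^n\Phi_t)\,g\big]=\mathbb Ef\;\mathbb Eg.$$

*Proof.* By density we may assume that $f$ is real, bounded, local and Lipschitz. Suppose that $|n_k|+|t_k|\to\infty$ and that $f_k=f\circ\sigma^{n_k}\Phi_{t_k}$ converges weakly in $L^2$ to $F$. It suffices to show that $F$ is constant, and we may pass to subsequences freely.

If $t_k\to t\in\mathbb R$, then $f\circ\Phi_{t_k}\to f\circ\Phi_t$ in $L^2$ and $|n_k|\to\infty$. The claim follows because $\sigma$ is mixing.

Otherwise we may assume that $|t_k|\ge k$ and $n_k/t_k\to w\in[-\infty,\infty]$. By Lemma 4.3, $f_k(x^s)-f_k(x)\to0$ for almost every soliton with $\bar v\ne w$. By the Banach–Saks theorem we may also assume that the Cesàro means of the $f_k$ converge to $F$ in norm. A subsequence of these means converges almost everywhere. Its pointwise upper limit is a version of $F$ that satisfies the hypothesis of Theorem 4.2. ∎

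**Corollary 4.6.** *The following hold for all $\beta,\theta>0$.*

*(i) For $f\in L^1(\mu)$, we have $\frac1t\int_0^tf(\Phi_{t'}x)\,dt'\to\mathbb Ef$ almost surely as $t\to\pm\infty$.*

*(ii) If a probability measure $\mu'$ is absolutely continuous with respect to $\mu$, then $\mu'(\Phi_t^{-1}A)\to\mu(A)$ for every Borel set $A$.*

*(iii) Each $\Phi_\tau$ with $\tau\ne0$ is mixing of all orders. For every $f\in L^2(\mu)$ of mean zero, the spectral measure of $f$ under the flow is absolutely continuous.*

*Proof.* Theorem 4.5 makes the flow ergodic, which gives (i). It also gives (ii), after approximating the density of $\mu'$ in $L^1$ by bounded functions.

The first part of (iii) is (K3). By (K3) again, the image in $\mathbb R/2\pi\mathbb Z$ of the spectral measure of $f$ is absolutely continuous. Lebesgue null sets project to null sets, so the measure itself is absolutely continuous. ∎

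**Remark 4.7.** The proof gives no rate of decay. It does not decide whether the flow is Bernoulli, and we have not treated generalized Gibbs ensembles.

## A Proofs of Lemma 2.4 and Theorem 2.5

*Proof of Lemma 2.4.* By reflection it suffices to consider positive sites. Put $m_{N+1}=0$ and
$$m_k=(\lambda-b_k-a_k^2m_{k+1})^{-1}\qquad(1\le k\le N).$$
The denominators are almost surely nonzero, and then $\chi^N_n=\prod_{k=1}^na_{k-1}m_k$. Note that $m_k$ depends only on the sites $\ge k$.

For a Gaussian variable $b$ there is $C_0\ge1$ with
$$\sup_z\mathbb E|z-b|^{-1/2}\le C_0,\qquad\mathbb E|\lambda-b|^{-1/2}\le C_0|\lambda|^{-1/2}.$$
We have
$$m_km_{k+1}=\frac1{(\lambda-b_k)(z-b_{k+1})-a_k^2},\qquad z=\lambda-a_{k+1}^2m_{k+2}.$$
Integrate first over $b_{k+1}$ and then over $b_k$, with all other variables fixed. The resulting mean of $|m_km_{k+1}|^{1/2}$ is at most $C_0^2|\lambda|^{-1/2}$.

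Apply this successively for $k=1,3,5,\dots$. If $n$ is odd, the last factor contributes at most $C_0$. Then integrate over the $a_k$. For $|\lambda|\ge1$ we obtain
$$\mathbb E|\chi^N_n|^{1/2}\le C_2^{\,n}\,|\lambda|^{-(n-1)/4},$$
with $C_2$ depending only on $\beta$ and $\theta$. Taking $\Lambda\ge\max(16,(2C_2)^4)$ gives (2.2) for finite $N$.

Constancy of the Wronskian of $\chi^N$ and $\chi^{N+1}$ gives
$$a_0(\chi_1^{N+1}-\chi_1^N)=a_N\,\chi_N^N\,\chi_{N+1}^{N+1}.$$
By (2.2) and the Borel–Cantelli lemma, the right side is almost surely summable. So $\chi_1^N$ converges, and by the three-term recursion every $\chi_n^N$ converges. Fatou's lemma extends (2.2) to $N=\infty$. Finally,
$$\mathbb E\|\chi^N-\chi\|^{1/4}\le\sum_n\mathbb E|\chi_n^N-\chi_n|^{1/4}\longrightarrow0.$$
Here (2.2) supplies both uniform integrability of each term and a summable bound. ∎

*Proof of Theorem 2.5.* Let $N$ be finite and fix all variables except $b_0$. The eigenvalues of $L_N$ with $\psi_0\ne0$ are exactly the solutions of $b^*(\lambda)=b_0$, and their eigenvectors are $\chi^N/\|\chi^N\|$. First order perturbation theory gives $\partial\lambda/\partial b_0=\psi_0^2$. Changing variables from $b_0$ to $\lambda$ on each branch of the rational function $b^*$ proves (2.3) for finite $N$.

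Let $Q$ be the measure defined by the right side of (2.3) for $N=\infty$. The density $\varrho$ is bounded and continuous. By Lemma 2.4 and bounded convergence, every test function satisfies
$$\int\psi_0^2H\,d\nu^N\longrightarrow\int H\,dQ.$$

Finitely supported vectors form a core for $L$, so $L_N\to L$ in the strong resolvent sense. Taking $H$ independent of $\psi$, we find that the $(x,\lambda)$-marginal of $Q$ is
$$\mu(dx)\,\langle\delta_0,1_{d\lambda}(L)\delta_0\rangle\qquad\text{on }\{|\lambda|>\Lambda\}.$$
By construction, $Q$ is carried by triples in which $\psi$ is a unit eigenvector with eigenvalue $\lambda$. Hence, almost surely, the spectral measure of $\delta_0$ on $\{|\lambda|>\Lambda\}$ is carried by eigenvalues. It therefore equals $\sum_\lambda\psi_0^2\,\delta_\lambda$.

Since eigenvalues are simple, $Q=\psi_0^2\nu$. This proves (i) and (ii). By shift invariance the same conclusion holds for every $\delta_n$, which proves (iii). ∎

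## B Proof of Theorem 3.2

We first work with $L_N$, in the coordinates $\alpha_n=\log a_n$ for $-N\le n<N$ and $b_n$ for $|n|\le N$. Apply (3.1) to these coordinates, with $\psi$ extended by zero. The algebraic identities in the proof of Proposition 3.1 remain valid. So $\Psi_s$ is a one-parameter group acting on pairs consisting of a matrix and one of its eigenvalues.

The eigenvalues of $L_N$ are simple and depend smoothly on the matrix. By continuity, the position of $\lambda$ in the ordered spectrum does not change with $s$. We have $\partial_{b_n}\lambda=\psi_n^2$ and $\partial_{\alpha_n}\lambda=2J_n$. Differentiating (3.1) at $s=0$ shows that, for each position in the spectrum, $\Psi_s$ is the flow of
$$\frac{d\alpha_n}{ds}=\tfrac12(\partial_{b_{n+1}}-\partial_{b_n})\lambda,\qquad\frac{db_n}{ds}=\tfrac12(\partial_{\alpha_n}-\partial_{\alpha_{n-1}})\lambda.$$
Derivatives with respect to absent variables are read as zero. This vector field is divergence free, because its mixed second derivatives cancel in pairs.

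The flow also conserves the energy $\sum b_n^2/2+\sum a_n^2$. Indeed, the derivative of the energy is
$$\sum_n\big[(b_n-b_{n+1})J_n+a_n^2(\psi_{n+1}^2-\psi_n^2)\big].$$
By the eigenvalue equation, the bracket equals $K_{n+1}-K_n$, where $K_n=a_{n-1}a_n\psi_{n-1}\psi_{n+1}$. The sum vanishes because $K_{\pm N}=0$.

In these coordinates, the only other factor in the density of $\mu$ is $\prod a_n^{2\theta}$. Under $\Psi_s$ it is multiplied by
$$\Delta_N=\Big(\frac{g_N\,g_{-N-1}}{g_{N-1}\,g_{-N}}\Big)^\theta,\qquad|\Delta_N-1|\le C_s(\psi_N^2+\psi_{-N}^2).$$
Let $G=\psi_0^2H$, where $H$ is a test function. For large $N$, a change of variables and summation over the eigenvalues give
$$\int G\,d\nu^N=\int(G\circ\Psi_s)\,\Delta_N\,d\nu^N.\tag{B.1}$$

By (3.1),
$$G\circ\Psi_s=\psi_0^2\cdot\frac{e^s}{g_{-1}g_0}\,H\circ\Psi_s,$$
which is again $\psi_0^2$ times a test function. By (2.2) and (2.3), replacing $\Delta_N$ by $1$ changes the right side of (B.1) by $O(2^{-N})$. Theorem 2.5(ii) now gives $\int G\,d\nu=\int G\circ\Psi_s\,d\nu$.

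Test functions determine finite measures, so $\Psi_s$ preserves the restriction of $\nu$ to the invariant set $\{\psi_0\ne0\}$. Since $\Psi_s$ commutes with $\sigma$, the same holds for $\{\psi_1\ne0\}$. These two invariant sets cover all solitons, so $\Psi_s$ preserves $\nu$. The assertion about $P$ follows from Remark 2.6. ∎

## References

[A1] Aggarwal A., Asymptotic scattering relation for the Toda lattice, preprint, 2025.

[A2] Aggarwal A., Effective velocities in the Toda lattice, *Comm. Pure Appl. Math.* **79** (2026), 2223, arXiv:2503.11407.

[AN1] Aggarwal A., Nicoletti M., Fluctuations for the Toda lattice, arXiv:2604.14346.

[AN2] Aggarwal A., Nicoletti M., Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.

[AGL] Aizenman M., Goldstein S., Lebowitz J.L., Ergodic properties of an infinite one dimensional hard rod system, *Comm. Math. Phys.* **39** (1975), 289–301.

[AM] Aizenman M., Molchanov S., Localization at large disorder and at extreme energies: an elementary derivation, *Comm. Math. Phys.* **157** (1993), 245–278.

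[BCM] Bulchandani V.B., Cao X., Moore J.E., Kinetic theory of quantum and classical Toda lattices, *J. Phys. A* **52** (2019), 33LT01.

[C] Coudène Y., On invariant distributions and mixing, *Ergodic Theory Dynam. Systems* **27** (2007), 109–112.

[FNRW] Ferrari P.A., Nguyen C., Rolla L.T., Wang M., Soliton decomposition of the box-ball system, *Forum Math. Sigma* **9** (2021), e60, arXiv:1806.02798.

[F] Flaschka H., The Toda lattice. II. Existence of integrals, *Phys. Rev. B* **9** (1974), 1924–1925.

[GT] Gesztesy F., Teschl G., Commutation methods for Jacobi operators, *J. Differential Equations* **128** (1996), 252–299.

[KT] Kuniba A., Takagi T., Bethe ansatz, inverse scattering transform and tropical Riemann theta function in a periodic soliton cellular automaton for $A^{(1)}_n$, *SIGMA* **6** (2010), 013, arXiv:0909.3759.

[KTT] Kuniba A., Takagi T., Takenouchi A., Bethe ansatz and inverse scattering transform in a periodic box-ball system, *Nuclear Phys. B* **747** (2006), 354–397.

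[KS] Kunz H., Souillard B., Sur le spectre des opérateurs aux différences finies aléatoires, *Comm. Math. Phys.* **78** (1980), 201–246.

[LL] Lanford O.E., Lebowitz J.L., Time evolution and ergodic properties of harmonic systems, *Lecture Notes in Phys.* **38**, Springer, 1975, 144–177.

[LLL] Lanford O.E., Lebowitz J.L., Lieb E.H., Time evolution of infinite anharmonic systems, *J. Stat. Phys.* **16** (1977), 453–461.

[R] Rokhlin V.A., Lectures on the entropy theory of measure-preserving transformations, *Russian Math. Surveys* **22** (1967), no. 5, 1–52.

[SW] Simon B., Wolff T., Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, *Comm. Pure Appl. Math.* **39** (1986), 75–90.

[Si] Sinai Ya.G., Ergodic properties of a gas of one-dimensional hard rods with an infinite number of degrees of freedom, *Funct. Anal. Appl.* **6** (1972), 35–43.

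[Sp] Spohn H., Hydrodynamic equations for the Toda lattice, arXiv:2101.06528.

[T] Teschl G., *Jacobi operators and completely integrable nonlinear lattices*, Amer. Math. Soc., 2000.

[VS] Volkovysskii K.L., Sinai Ya.G., Ergodic properties of an ideal gas with an infinite number of degrees of freedom, *Funct. Anal. Appl.* **5** (1971), 185–187.
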